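\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\oc}{\mathcal{O}}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\mc}{\mathcal{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\PN}{\mathbb{P}^N}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\DB}{\underline{\Omega}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Barth's theorem for arbitrary singularities.}
\author{Claude}
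\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction.}

The ground field is $\bC$. A variety is a reduced quasi-projective scheme, possibly reducible, and cohomology has rational coefficients unless others are indicated.

Let $Y\subset\PN$ be a closed subvariety of dimension $n$ and codimension $c$. If $Y$ is smooth, Barth's theorem (\cite{Ba}) says that $H^i(\PN)\to H^i(Y)$ is bijective for $i\leq n-c$, and $\Pic Y=\bZ$ as soon as $n-c\geq2$ (\cite{La}). Barth's theorem extends to local complete intersections (\cite{Og}, \cite{FL}), but not to all varieties: the union of $k\geq3$ general linear spaces of codimension $c$ in $\bP^{kc-1}$ has an extra class in degree $k-2$. The problem is then to determine how much of the theorem holds when nothing is assumed about the singularities. The bounds of Faltings and Lyubeznik on cohomological dimension (\cite{Fa}, \cite{Ly}) give bijectivity for $i\leq \frac nc-1$, and in a range about twice as long if $Y$ is normal. For large $c$ this is a small part of Barth's range. Other extensions, such as \cite{Bo} and \cite{Lat}, put conditions on the singularities.

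Here we solve the problem in each degree and each weight of the mixed Hodge structure. The answer (Thm. \ref{Barth}) is that
$$
\Gr^W_wH^i(\PN)\longrightarrow \Gr^W_wH^i(Y)\quad\text{is bijective if}\quad w+c\,(i-w+1)\leq n,
$$
for every $Y$, and that the inequality is optimal for all $c\geq1$ and $i\geq w\geq0$. For $w=0$ this is the bound of Faltings and for $w=i$ it is that of Barth. In particular:

1) the pure part of the cohomology of an arbitrary variety satisfies Barth's theorem in the full range $i\leq n-c$;

2) if $n-c\geq2$, every irreducible $Y$ has Picard number one, and $\Pic Y$ is generated by $\oc_Y(1)$ if $Y$ is moreover seminormal (Cor. \ref{Picard});

3) if $Y$ has rational singularities, $H^i(Y,\oc_Y)=0$ for $0<i\leq n-c$ (Cor. \ref{rational}).

Everything follows from Lemma \ref{TheLemma}, which compares $Y$ with the fibre powers of a resolution. Each new factor costs $c$ dimensions, as in a self-intersection, but it also lowers the weight. The tower used in the proof is the standard one of Adams and Amitsur. It is close to the multiple point spectral sequence of \cite{GM}, which was applied to the topology of images of finite maps in \cite{Ho}.

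In the last section the same lemma gives an Akizuki--Nakano theorem for arbitrary singularities, in the optimal range $p+cq<n$, and a lower bound for the depth of the Du Bois complexes (Thm. \ref{Nakano}).

\section{Descent Lemma and first consequences.}

\begin{definition}
Let $n\geq0$ and $c\geq1$ be integers. A variety $Y$ is \emph{of class $(n,c)$} if its irreducible components have dimension $\geq n$ and its Zariski tangent spaces have dimension $\leq n+c$.
\end{definition}

The second condition means that $Y$ is locally a closed subvariety of a smooth variety of dimension $n+c$.

\begin{notations}
\label{MHM}
We write $D(Y)$ for the bounded derived category of mixed Hodge modules on $Y$ (\cite{S2}, \S4), $\hc^k$ for its cohomology functors and $\bQ_Y$ for its constant object. The functors $f^*$, $f_*$, $f_!$, $\otimes$ lift the derived functors on constructible complexes, and $\hc^k$ lifts perverse cohomology. The resulting mixed Hodge structures on $H^k(Y)$ and $H^k_c(Y)$ are those of Deligne (\cite{S3}). We write $A\in D^{\geq a}$ if $\hc^kA=0$ for $k<a$. The following facts will be used.
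\begin{itemize}
\item[(a)] If the ordinary cohomology sheaves of the constructible complex underlying $A$ vanish in degrees $<a$, then $A\in D^{\geq a}$. This is because $i^!$ is left exact on ordinary sheaves, for $i$ the inclusion of a stratum.
\item[(b)] If $A\in D^{\geq a}$ and $B\in D^{\geq b}$, then $A\boxtimes B\in D^{\geq a+b}$. If $i$ is the inclusion of the zero set of one function, then $i^*A\in D^{\geq a-1}$ (\cite{BBD}, 4.2.8 and 4.1.10).
\item[(c)] If $Y$ is affine and $A\in D^{\geq0}$, then $H^k_c(Y,A)=0$ for $k<0$ (Artin's theorem, \cite{BBD}, 4.1).
\item[(d)] If $f:T\to Y$ is a proper morphism of varieties, then $\hc^k(f_*\bQ_T)$ and $H^k_c(T)$ have weights $\leq k$ (\cite{S2}, 4.5).
\item[(e)] If $Y$ is irreducible and $\nu:\tilde Y\to Y$ is a projective resolution, then $\nu_*\bQ_{\tilde Y}$ is the direct sum of $IC_Y[-\dim Y]$ and of an object with smaller support (decomposition theorem, \cite{S2}, 4.5).
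\end{itemize}
\end{notations}

\begin{lemma}[descent lemma]
\label{TheLemma}
Let $Y$ be of class $(n,c)$. Let $\Phi$ be a cohomological functor from $D(Y)$ to an abelian category, and put $\Phi^k(A)=\Phi(A[k])$. Assume that $\Phi^k(\mc)=0$ for every mixed Hodge module $\mc$ and every $k<0$. If $\Phi^k(\bQ_Y)\neq0$, there exist an integer $j\geq0$ and a projective morphism of varieties $f:T\to Y$ such that
$$
k+(c-1)j\geq n\qquad\text{and}\qquad \Phi^{k-j}(f_*\bQ_T)\neq0 .
$$
\end{lemma}

\begin{proof}
By truncation, the assumption on $\Phi$ gives
\begin{equation}
\label{left}
A\in D^{\geq a},\quad m<a\quad\Longrightarrow\quad\Phi^m(A)=0.
\end{equation}

Let $Y_\alpha$ be the irreducible components of $Y$, and let $\nu:\tilde Y\to Y$ be the disjoint union of projective resolutions of the $Y_\alpha$. By (e) the object
$$
I=\bigoplus_\alpha IC_{Y_\alpha}[-\dim Y_\alpha]\ \in D^{\geq n}
$$
is a direct summand of $\nu_*\bQ_{\tilde Y}$. Complete the composite $u:\bQ_Y\to\nu_*\bQ_{\tilde Y}\to I$ to a distinguished triangle
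\begin{equation}
\label{triangle}
J\longrightarrow\bQ_Y\stackrel{u}{\longrightarrow}I\longrightarrow J[1].
\end{equation}

Being a summand of $\nu_*\bQ_{\tilde Y}$, the complex $I$ has no ordinary cohomology sheaf in negative degree. The section $u(1)$ of its zeroth cohomology sheaf is non-zero at the general point of each $Y_\alpha$. Since the support of a section is closed, $u(1)$ has a non-zero germ at every point of $Y$. Hence the ordinary cohomology sheaves of $J$ lie in degrees $\geq1$, and those of $J^{\otimes l}$ in degrees $\geq l$. Fix $l>\max(k,0)$. By (a) and \eqref{left},
\begin{equation}
\label{tail}
\Phi^k(J^{\otimes l})=0.
\end{equation}

Tensoring \eqref{triangle} with $J^{\otimes a}$ for $0\leq a<l$, we see that $\bQ_Y$ is an iterated extension of $J^{\otimes l}$ and of the objects $J^{\otimes a}\otimes I$. For every $B$, \eqref{triangle} also gives a triangle
$$
I\otimes B[-1]\longrightarrow J\otimes B\longrightarrow B\longrightarrow I\otimes B.
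$$
So, by induction on $a$, $J^{\otimes a}\otimes I$ is an iterated extension of objects $I^{\otimes(j+1)}[-j]$ with $0\leq j\leq a$. As $\Phi^k(\bQ_Y)\neq0$, it follows from \eqref{tail} that for some $j\geq0$
\begin{equation}
\label{nonzero}
\Phi^{k-j}(I^{\otimes(j+1)})\neq0.
\end{equation}

Next we show that
\begin{equation}
\label{tensor}
A\in D^{\geq a},\quad B\in D^{\geq b}\quad\Longrightarrow\quad A\otimes B\in D^{\geq a+b-(n+c)}.
\end{equation}
This is a local statement, so we may suppose that $Y$ lies in a smooth variety of dimension $n+c$. Then the diagonal $\delta:Y\to Y\times Y$ is defined, near each of its points, by $n+c$ equations. Since $A\otimes B=\delta^*(A\boxtimes B)$, \eqref{tensor} follows from (b).

By \eqref{tensor} we have $I^{\otimes(j+1)}\in D^{\geq n-jc}$. Together with \eqref{left} and \eqref{nonzero} this gives $k-j\geq n-jc$, which is the required inequality. Finally let $T$ be the reduced fibre product of $j+1$ copies of $\tilde Y$ over $Y$. By the K\"unneth formula and proper base change, $f_*\bQ_T=(\nu_*\bQ_{\tilde Y})^{\otimes(j+1)}$. This has $I^{\otimes(j+1)}$ as a direct summand, so $\Phi^{k-j}(f_*\bQ_T)\neq0$ by \eqref{nonzero}.
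\end{proof}

The first two functors to which we apply the lemma come from the weight filtration.

\begin{theorem}[Artin vanishing with weights]
\label{Artin}
Let $Y$ be of class $(n,c)$, and let $i,w$ be integers such that $w+c(i-w)<n$. Then:\\
(i) $\Gr^W_w\hc^i(\bQ_Y)=0$;\\
(ii) if $Y$ is affine, $\Gr^W_wH^i_c(Y)=0$.
\end{theorem}

\begin{proof}
Take $\Phi=\Gr^W_w\hc^0$ in case (i) and $\Phi=\Gr^W_wH^0_c(Y,-)$ in case (ii). These functors are cohomological because $\Gr^W_w$ is exact. They satisfy the assumption of Lemma \ref{TheLemma}, the first trivially and the second by (c). Suppose $\Phi^i(\bQ_Y)\neq0$, and let $j$ and $T$ be given by the lemma. By (d), $w\leq i-j$. Hence
$$
n\leq i+(c-1)j\leq i+(c-1)(i-w)=w+c(i-w),
$$
a contradiction.
\end{proof}

\begin{corollary}
Let $Y$ be projective of class $(n,c)$ and let $D\subset Y$ be any effective ample Cartier divisor. Then $\Gr^W_wH^i(Y)\to\Gr^W_wH^i(D)$ is bijective if $w+c(i-w+1)<n$.
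\end{corollary}

\begin{proof}
The variety $Y\setminus D$ is affine of class $(n,c)$, and $H^k(Y,D)=H^k_c(Y\setminus D)$. Apply Theorem \ref{Artin} (ii) in degrees $i$ and $i+1$.
\end{proof}

\begin{corollary}
Let $V$ be a smooth connected variety of dimension $m$, let $2\leq c\leq m$, and let $Y\subset V$ be a closed subvariety whose components have codimension $\leq c$. Give $\oc_V$ the weight $m$. For $q\geq c$, all the weights of the local cohomology module $\hc^q_Y(\oc_V)$ are at least
$$
m+q+\frac{q-c}{c-1}.
$$
\end{corollary}

\begin{proof}
Let $i$ be the inclusion of $Y$ and $\bD$ the duality functor. The mixed Hodge module in question is
$$
\hc^q(i_*i^!\bQ_V[m])=i_*\bD(\hc^{m-q}\bQ_Y)(-m).
$$
Its weights are the numbers $2m-w=m+q+(m-q-w)$, where $w$ is a weight of $\hc^{m-q}\bQ_Y$. As $Y$ is of class $(m-c,c)$, Theorem \ref{Artin} (i) gives $(c-1)(m-q-w)\geq q-c$.
\end{proof}

\section{Application to singular subvarieties of $\PN$.}

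\begin{theorem}
\label{Barth}
Fix integers $c\geq1$ and $i\geq w\geq0$. For a closed subvariety $Y\subset\PN$, $N=n+c$, consider the restriction map
$$
r:\Gr^W_wH^i(\PN)\longrightarrow\Gr^W_wH^i(Y).
$$
(i) If $n\geq w+c(i-w+1)$, then $r$ is bijective for every non-empty $Y$ whose components have dimension $\geq n$.\\
(ii) If $n=w+c(i-w+1)-1$, there is a $Y$ of pure dimension $n$ for which $r$ is not surjective. When $i=w\geq1$ it can be chosen irreducible.
\end{theorem}

\begin{remark}
Three special cases of (i) are worth stating.
\begin{itemize}
\item The weights of $H^i(Y)$ lie in $[0,i]$, so $H^i(\PN)\simeq H^i(Y)$ for $c(i+1)\leq n$. This is the known bound (\cite{Fa}, \cite{Ly}).
\item For $i\leq 2n-N$ we get $H^i(Y)=H^i(\PN)\oplus W_{i-1}H^i(Y)$.
\item Hence Barth's theorem holds as it stands for every $Y$ whose cohomology is pure, for instance for every $Y$ paved by affine spaces.
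\end{itemize}
\end{remark}

For $Y\subset\PN$ we put $U=\PN\setminus Y$, we denote by $\hat Y\subset\bC^{N+1}$ the affine cone over $Y$, and we put $\hat U=\bC^{N+1}\setminus\hat Y$. There are exact sequences of mixed Hodge structures
\begin{gather}
\label{pair}
H^k_c(U)\to H^k(\PN)\to H^k(Y)\to H^{k+1}_c(U)\to H^{k+1}(\PN),\\
\label{Gysin}
H^{k-2}_c(U)(-1)\to H^k_c(U)\to H^{k+1}_c(\hat U)\to H^{k-1}_c(U)(-1).
\end{gather}
The second arises because $\hat U$ is the complement of the zero section in a line bundle over $U$.

For a mixed Hodge structure $H$ put $H^{w,0}=\Gr_F^w\Gr^W_wH_\bC$; this is an exact functor of $H$. The Hodge types $(p,q)$ occurring in $H^k_c(Z)$, for any variety $Z$, satisfy $0\leq p,q\leq\dim Z$ (\cite{De}, 8.2.4, applied to a compactification and its boundary). So the outer terms of \eqref{Gysin} have no part of type $(w,0)$, and
\begin{equation}
\label{cone}
H^k_c(U)^{w,0}\simeq H^{k+1}_c(\hat U)^{w,0}.
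\end{equation}

\begin{lemma}
\label{example}
For all $c\geq1$ and $w\geq0$ there is a closed subvariety $Y_0\subset\bP^{w+2c-1}$ of pure codimension $c$, irreducible if $w\geq1$, whose complement satisfies $H^{w+1}_c(U_0)^{w,0}\neq0$.
\end{lemma}

\begin{proof}
If $w=0$, take two disjoint linear spaces of dimension $c-1$.

Let $w\geq1$, and set $n_0=w+c-1$, $N_0=n_0+c$. Take an abelian variety $A\subset\bP^R$ of dimension $n_0$, with $R>N_0$. Project it to $\bP^{N_0}$ from a general centre $\Lambda$, and let $\nu:A\to Y_0$ be the resulting finite map onto the image.

The secant and tangent lines of $A$ are parametrized by the blow-up of $A\times A$ along the diagonal, which has dimension $2n_0$. The lines meeting $\Lambda$ form a Schubert variety of codimension $N_0$. By Kleiman's transversality theorem, its preimage in the blow-up has dimension $\leq2n_0-N_0=w-1$. So there is a closed subset $D\subset Y_0$ of dimension $\leq w-1$ such that, over $Y_0\setminus D$, the map $\nu$ is injective and unramified, hence an isomorphism. In the Mayer--Vietoris sequence
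$$
H^w(Y_0)\longrightarrow H^w(A)\oplus H^w(D)\longrightarrow H^w(\nu^{-1}D)
$$
the last term has no part of type $(w,0)$, because $\dim\nu^{-1}D<w$. Thus $H^w(Y_0)^{w,0}$ maps onto $H^0(A,\Omega^w_A)$, which is non-zero since $w\leq n_0$. As $H^w(\bP^{N_0})^{w,0}=0$, the claim follows from \eqref{pair}.
\end{proof}

\begin{proof}[Proof of \ref{Barth}]
(i) By \eqref{pair} it is enough to show that, for all integers $k$ and $v$,
\begin{equation}
\label{U}
v+c(k-v)\leq n\quad\Longrightarrow\quad\Gr^W_vH^k_c(U)=0 .
\end{equation}
We argue by induction on $k$, the case $k<0$ being trivial. By (d) we may suppose $v\leq k$, and then $k\leq v+c(k-v)\leq n$. So $H^{k+1}_c(\bC^{N+1})=0$, and $H^{k+1}_c(\hat U)$ is a quotient of $H^k_c(\hat Y)$. The cone $\hat Y$ is affine of class $(n+1,c)$, so Theorem \ref{Artin} (ii) gives $\Gr^W_vH^{k+1}_c(\hat U)=0$. By \eqref{Gysin}, $\Gr^W_vH^k_c(U)$ is then a quotient of $(\Gr^W_{v-2}H^{k-2}_c(U))(-1)$. This vanishes by induction, since $(k-2,v-2)$ also satisfies the inequality in \eqref{U}.

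(ii) Put $j=i-w$ and take $Y_0$ as in Lemma \ref{example}. We have $N+1=w+2c+jc$. Consider the open set
$$
\hat U=\hat U_0\times(\bC^c\setminus\{0\})^j\ \subset\ \bC^{w+2c}\times(\bC^c)^j=\bC^{N+1}.
$$
Its complement is the cone over a subvariety $Y\subset\PN$ of pure codimension $c$, and $Y=Y_0$ if $j=0$. By \eqref{cone}, $H^{w+2}_c(\hat U_0)^{w,0}\neq0$. Since $H^1_c(\bC^c\setminus\{0\})=\bQ$ is of type $(0,0)$, the K\"unneth formula gives $H^{i+2}_c(\hat U)^{w,0}\neq0$. By \eqref{cone} again, $\Gr^W_wH^{i+1}_c(U)\neq0$. But $H^{i+1}(\PN)$ is pure of weight $i+1>w$, so \eqref{pair} identifies this group with the cokernel of $r$.
\end{proof}

\begin{corollary}[compare with \cite{La} and \cite{Ly}, \S11]
\label{Picard}
Let $Y\subset\PN$ be an irreducible closed subvariety of dimension $n$, with hyperplane class $h$, and assume $2n\geq N+2$.\\
(i) For every vector bundle $E$ on $Y$ and every $k$ with $2k\leq 2n-N$, the class $c_k(E)\in H^{2k}(Y)$ is a multiple of $h^k$.\\
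(ii) $\Pic Y\simeq\bZ\cdot\oc_Y(1)\oplus H^1(Y,\oc_Y)$. In particular every non-constant morphism from $Y$ to a projective variety is finite.\\
(iii) If $Y$ is seminormal, $\Pic Y=\bZ\cdot\oc_Y(1)$.
\end{corollary}

\begin{proof}
We may suppose $n<N$.

(i) A twist of $E$ is the pull-back of a bundle on a Grassmannian. So $c_k(E)$ and $h^k$ span a sub-Hodge structure of $H^{2k}(Y)$ which is pure of weight $2k$. It injects into $\Gr^W_{2k}H^{2k}(Y)$, and this is spanned by $h^k$ by Theorem \ref{Barth}.

(ii) As $Y$ is irreducible and $2n>N$, it is simply connected (\cite{FL}, \S5). Hence $H^1(Y,\bZ)=0$ and $H^2(Y,\bZ)$ has no torsion. By the exponential sequence the kernel of $c_1:\Pic Y\to H^2(Y,\bZ)$ is $H^1(Y,\oc_Y)$, and by (i) the image is infinite cyclic. Write $h=m\,c_1(A)$, where $c_1(A)$ is a generator and $m\geq1$. Since the kernel is divisible, we can choose $A$ with $A^{\otimes m}\simeq\oc_Y(1)$.

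That $m=1$ is a known consequence of the connectedness theorem (cf. \cite{Go}); here is the argument. Let $S=\bigoplus_{k\geq0}H^0(Y,A^{\otimes k})$, and let $Z=\mathrm{Proj}(S\otimes S)$ for the total grading. This is an irreducible projective variety of dimension $2n+1$. The coordinates $x_a\in S_m$ of $\PN$ define a finite morphism $(x_a\otimes1,\,1\otimes x_a):Z\to\bP^{2N+1}$. The equations $x_a\otimes1=1\otimes x_a$ define a linear space of codimension $N+1<\dim Z$, so its preimage in $Z$ is connected (\cite{FL}, Thm. 2.1). This preimage consists of the pairs $(t,\zeta t)$, up to a common scalar, where $t$ is a non-zero vector of the line bundle $A^{-1}$ and $\zeta^m=1$. It has $m$ connected components, so $m=1$.

If a morphism from $Y$ to a projective space is not constant, the pull-back of $\oc(1)$ is numerically a positive multiple of $h$. So no curve is contracted.

(iii) Let $\DB^0_Y$ be the zeroth Du Bois complex. For $Y$ seminormal its zeroth cohomology sheaf is $\oc_Y$ (\cite{S3}, \S5). Hence $H^1(Y,\oc_Y)$ injects into $\bH^1(Y,\DB^0_Y)=\Gr^0_FH^1(Y,\bC)=0$.
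\end{proof}

\begin{remark}
The fact that the Picard number is one can also be obtained from the numerical method used for smooth varieties in \cite{AC}. Let $D$ be a Cartier divisor on $Y$, and use indices for the pull-backs to $Y\times Y$. The class $\sum_a h_1^ah_2^{N-a}\cap[Y\times Y]$ is supported on the diagonal, where $D_1-D_2$ is trivial. Multiplying it by $(D_1-D_2)^2h_1^{2n-N-2}$ gives $(D^2h^{n-2})(h^n)=(Dh^{n-1})^2$, which is the case of equality in the Hodge index theorem.
\end{remark}

\begin{corollary}
\label{rational}
Let $Y\subset\PN$ be an irreducible closed subvariety of dimension $n$ with rational singularities. Then $H^i(Y,\oc_Y)=0$ for $0<i\leq2n-N$.
\end{corollary}

\begin{proof}
Let $\tilde Y\to Y$ be a projective resolution. Rational singularities are Du Bois (\cite{S3}, \S5), so $H^i(Y,\bC)\to H^i(Y,\oc_Y)=H^i(\tilde Y,\oc_{\tilde Y})$ is surjective. This map factors through $H^i(\tilde Y,\bC)$, which is pure, so it kills $W_{i-1}H^i(Y,\bC)$. It also kills the image of $H^i(\PN,\bC)$, since $i>0$. By Theorem \ref{Barth} these two subspaces span $H^i(Y,\bC)$.
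\end{proof}

\section{Application to the Du Bois complexes.}

\begin{notations}
Let $\DB^p_Y$ be the $p$-th Du Bois complex of $Y$ (\cite{DB}). It has coherent cohomology sheaves, in degrees $\geq0$, and it equals $\Omega^p_Y$ if $Y$ is smooth. For $Y$ projective, $\bH^q(Y,\DB^p_Y)=\Gr^p_FH^{p+q}(Y,\bC)$. Only weights $w\geq p$ contribute to this group. So, for $Y\subset\PN$ of pure dimension $n$ and codimension $c$, Theorem \ref{Barth} gives
$$
H^q(\PN,\Omega^p_{\PN})\simeq\bH^q(Y,\DB^p_Y)\qquad\text{if}\quad p+c(q+1)\leq n.
$$
To treat negative twists we use Saito's triangulated functors $G^p=\Gr^F_{-p}\DR$ from $D(Y)$ to $D^b_{coh}(\oc_Y)$. They have the following properties.
\begin{itemize}
\item[(f)] $G^p(\bQ_Y)=\DB^p_Y[-p]$ (\cite{S3}, \S4).
\item[(g)] $G^p$ commutes with projective direct images, and $G^{-p}(\bD\mc)$ is the Grothendieck dual of $G^p(\mc)$ (\cite{S1}, \S\S2.3--2.4, and \cite{S2}). For a mixed Hodge module $\mc$, the complex $G^p(\mc)$ lies in degrees $\leq0$.
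\item[(h)] If $Y$ is projective, $L$ is ample and $\mc$ is a mixed Hodge module, then $\bH^k(Y,G^p(\mc)\otimes L^{-1})=0$ for $k<0$ (Saito's vanishing theorem, \cite{S2}, 2.33).
\end{itemize}
\end{notations}

\begin{theorem}
\label{Nakano}
Let $Y$ be of class $(n,c)$, and let $p,q\geq0$ satisfy $p+cq<n$.\\
(i) If $Y$ is projective and $L$ is an ample line bundle, then $\bH^q(Y,\DB^p_Y\otimes L^{-1})=0$.\\
(ii) For every closed point $y\in Y$ the local cohomology $\bH^q_y(\DB^p_Y)$ vanishes. In other words, $\mathrm{depth}_y\,\DB^p_Y\geq\frac{n-p}{c}$.
\end{theorem}

\begin{proof}
Take $\Phi(A)=\bH^0(Y,G^p(A)\otimes L^{-1})$ in case (i) and $\Phi(A)=\bH^0_y(G^p(A))$ in case (ii). In case (i) the assumption of Lemma \ref{TheLemma} is (h). In case (ii), local duality and (g) show that $\Phi^k(\mc)$ is the Matlis dual of the stalk at $y$ of the $(-k)$-th cohomology sheaf of $G^{-p}(\bD\mc)$. This sheaf is zero for $k<0$.

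By (f) the group under consideration is $\Phi^{p+q}(\bQ_Y)$. Suppose it is not zero, and let $j$ and $f:T\to Y$ be given by the lemma. By (f) and (g), the complex $G^p(f_*\bQ_T)=Rf_*\DB^p_T[-p]$ lies in degrees $\geq p$. As $\Phi^{p+q-j}(f_*\bQ_T)\neq0$, this forces $j\leq q$. Hence
$$
n\leq p+q+(c-1)j\leq p+cq,
$$
a contradiction.
\end{proof}

\begin{remark}
Vanishing of this kind is known for $p+q<n-\mathrm{lcdef}(Y)$, where $\mathrm{lcdef}$ is the local cohomological defect (\cite{MP}, \cite{PS}). That range is the better one when the defect is small, for example for local complete intersections. If only $n$ and $c$ are given, Faltings' bound on the defect turns it into $cp+cq<n$. Theorem \ref{Nakano} removes the factor $c$ in front of $p$.
\end{remark}

The range in Theorem \ref{Nakano} (i) cannot be enlarged.

\begin{proposition}
For all $c\geq1$ and $p,q\geq0$ there are a projective variety $Y$ of pure dimension $n=p+cq$ and of class $(n,c)$, and an ample line bundle $L$ on $Y$, such that $\bH^q(Y,\DB^p_Y\otimes L^{-1})\neq0$.
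\end{proposition}

\begin{proof}
In $\bP^{c(q+1)}$, divide all the coordinates but one into $q+1$ blocks of size $c$. Let $\Lambda_a$ be the linear space on which the $a$-th block vanishes, and put $Z=\bigcup\Lambda_a$. The intersections of the $\Lambda_a$ form a cubical hyperresolution of $Z$, so $\DB^0_Z$ is the complex
$$
\bigoplus_a\oc_{\Lambda_a}\longrightarrow\bigoplus_{a<b}\oc_{\Lambda_a\cap\Lambda_b}\longrightarrow\cdots
$$
Its last term, in degree $q$, is the structure sheaf of a point. The other intersections are projective spaces of positive dimension, on which $\oc(-1)$ has no cohomology. Thus $\bH^q(Z,\DB^0_Z(-1))=\bC$.

Let $F$ be a smooth hypersurface of degree $p+3$ in $\bP^{p+1}$, so that $\Omega^p_F\simeq\oc_F(1)$. Put $Y=Z\times F$ and $L=\oc_Z(1)\boxtimes\oc_F(1)$. Then $Y$ has pure dimension $p+cq$, and codimension $c$ in the smooth variety $\bP^{c(q+1)}\times F$. Multiplying the hyperresolution by $F$, we see that $\DB^0_Z\boxtimes\Omega^p_F$ is a direct summand of $\DB^p_Y$. So $\bH^q(Y,\DB^p_Y\otimes L^{-1})$ contains $\bH^q(Z,\DB^0_Z(-1))\otimes H^0(F,\oc_F)\neq0$.
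\end{proof}

\end{document}
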